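# Equations for the moduli stack of semi-stable $p$-adic Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Hartl and Hellmann, the semi-stable representations of given Hodge type of the Galois group of a $p$-adic field $K$ are parametrized by an open substack of the stack of filtered $(\varphi,N)$-modules. We determine this substack for every $K$, every rank and every Hodge type. The weakly admissible locus splits into finitely many semi-algebraic pieces. On each piece a point is admissible precisely when certain rational functions have residues algebraic over $\mathbb F_p$, and these residues give the reduction modulo $p$. For crystalline representations of regular type and rank at least two, a single rational map can replace the pieces if and only if the rank is two and $K=\mathbb Q_p$. In that case we give the map in closed form.

## 1. Introduction

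Fix a finite extension $K$ of $\mathbb Q_p$ and write $\mathscr G_K$ for its absolute Galois group. By the theorem of Colmez and Fontaine, the inequalities of weak admissibility decide whether a filtered $(\varphi,N)$-module comes from a representation of $\mathscr G_K$. The $p$-adic Langlands program calls for families of representations, and for families these inequalities no longer suffice. For instance, the rank one module with Frobenius $a$ over the circle $|a|=1$ is weakly admissible everywhere, but at the Gauss point it belongs to no continuous character. In this article we find the missing conditions.

Let $\mathscr D^{\rm ad}_{\varphi,N,\mu}$ be the adic stack of filtered $(\varphi,N)$-modules of rank $d$ and Hodge type $\mu$. Building on [Ki], [PR] and [He1], Hartl and Hellmann proved that an open substack $\mathscr D^{\rm ad,adm}_{\varphi,N,\mu}$ carries the universal family of semi-stable representations of type $\mu$ [HH, Theorem 8.15]. They define this *admissible locus* through Frobenius invariants over a period ring, and do not describe it in terms of $(\Phi,N,\mathcal F^\bullet)$.

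It is known from [KL] and [He2] that the variation of the residual representation obstructs admissibility. The stacks of Wang-Erickson [WE] and Emerton–Gee [EG] carry the residual representation, but they are not given in the coordinates of filtered modules. For one module at a time, Caruso and Lubicz [CL] compute the reduction by an algorithm. The result closest to ours is Rozensztajn's [Ro]: for $d=2$ and $K=\mathbb Q_p$, the locus with given reduction is a finite union of open discs with closed discs removed. Her method needs a one-dimensional parameter space.

To state our results, let $X$ be the affine variety of triples $D=(\Phi,N,G)$. Here $(\Phi,N)$ are the matrices of a $(\varphi,N)$-module, and the columns of $G\in\operatorname{Res}_{K/\mathbb Q_p}\mathrm{GL}_d$ are a basis adapted to a filtration of type $\mu$. Let $X^{\rm adm}\subset X^{\rm ad}$ be the preimage of the admissible locus. A point $x\in X^{\rm ad}$ gives a filtered module $D_x$ over a completed algebraic closure of its residue field, which we equip with its rank one valuation.

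Choose one irreducible $\overline{\mathbb F}_p$-representation of $\mathscr G_K$ in each class modulo unramified twists. A semisimple representation then has the form $\bigoplus_{i=1}^s\sigma_i\otimes{\rm ur}_{a_i}$. Its *type* is the multiset of the $\sigma_i$. Its *Frobenius coordinates* are the $s$ non-leading coefficients of the polynomials $\prod_{\sigma_i=\sigma}(T-a_i^{\dim\sigma})$. These data classify it, because an irreducible $\sigma$ is induced from a character over the unramified extension of degree $\dim\sigma$.

**Theorem 4.3.** *The weakly admissible locus of $X$ has a partition into finitely many semi-algebraic sets $S$. For each $S$ there are a type $\tau$, a power $q$ of $p$, and rational functions $\Lambda_1,\dots,\Lambda_s$ with $s\le d$, defined and bounded by $1$ on $S$, such that the following hold.*

*(a) A point $x\in X^{\rm ad}$ lies in $X^{\rm adm}$ if and only if $D_x$ lies in some $S$ and the residues of the $\Lambda_i(D_x)$ are algebraic over $\mathbb F_p$.*

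*(b) In this case the semisimplified reduction of the universal representation at $x$ has type $\tau$, and these residues are the $q$-th powers of its Frobenius coordinates.*

*(c) The sets and the functions are obtained, by elimination theory over a finite field, from the minors of the explicit matrix $\mathcal A$ of Construction 3.1.*

In particular, the locus with given reduction is semi-algebraic in every rank and over every $K$. The main step is to show that the infinite product defining the period morphism of [PR] can be cut off after an explicit number of factors without changing the reductions.

One would prefer a single rational map to a partition. This is almost never possible.

**Theorem 5.2.** *If the flag variety of type $\mu$ has dimension at least $d$, then no rational map to a projective space detects admissibility on the crystalline locus.*

For regular $\mu$ and $d\ge2$, this leaves only $d=2$, $K=\mathbb Q_p$. There such a map exists (Corollary 6.5). It is built from a rational function $\Lambda\in\mathbb Q(a)$ given by a closed formula in Krawtchouk numbers. For every prime $p$, every weight $k$ and $|a|<1$, the reduction of $V_{k,a}$ is reducible if and only if $|\Lambda(a)|\le1$, and Theorem 6.1 computes it. The earlier explicit computations, such as [BLZ], [BG], [BGV], [GM] and, for $p=2$, [BV], restrict the slope.

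We have no formula of comparably small size in general: the matrix $\mathcal A$ is explicit but very large. We also leave open whether a single map exists in the remaining cases where the flag variety is $\mathbb P^{d-1}$.

**Notations.** Let $K_0$ be the maximal unramified subfield of $K$, with integers $W$, and put $f=[K_0:\mathbb Q_p]$, $e=[K:K_0]$. Let $\pi$ be a uniformizer with minimal polynomial $E\in W[u]$, and let $K_\infty$ be generated by a compatible system of $p$-power roots of $\pi$. Put $R_W=R\otimes_{\mathbb Z_p}W$. The map $\varphi$ is $R$-linear, is the Frobenius on $W$, and sends $u$ to $u^p$. The unramified character ${\rm ur}_a$ sends a geometric Frobenius to $a$.

After a Tate twist we assume that all $\mu_{\psi,j}$ lie in $[0,h]$, with $h\ge1$. We view $X$ over a finite extension $F$ of $\mathbb Q_p$ containing all conjugates of $K$, and enlarge $F$ freely. It is reduced by [HH, Theorem 3.2].

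The letter $L$ denotes $\overline{\mathbb Q}_p$ or a complete algebraically closed extension of it with a rank one valuation. Its residue field is $\tilde L$. We call $D\in X(L)$ *admissible* if the corresponding rank one point lies in $X^{\rm adm}$, and then write $V(D)$ for the fiber of the universal family.

A *semi-algebraic set* is a finite Boolean combination of conditions $|g_1|\le|g_2|$, where the $g_i$ are regular functions over $\overline{\mathbb Q}_p$. It has $L$-points for every $L$. Robinson's quantifier elimination [HHM, Theorem 2.1.1] shows that weak admissibility is a semi-algebraic condition. It also gives:

**(T)** An inclusion of semi-algebraic sets that holds over $\overline{\mathbb Q}_p$ holds over every $L$.

## 2. A truncated period morphism

Put $c=2eh$, and let $m\ge1$ be minimal with $p^{m+1}>(m+2)c$. Then $p^i-ic>c$ for all $i>m$.

Let $A$ be a reduced affinoid $F$-algebra. Put $\mathfrak S=A^\circ_W[[u]]$ and $\mathfrak T=\mathfrak S/(E^h)$. The ring $\mathfrak T$ is finite free over $A^\circ$, its $u$-adic and $p$-adic topologies agree, and $\mathfrak T[1/u]=\mathfrak T[1/p]$. For $\nu\ge1$ we write $\mathcal U_\nu=1+u^\nu M_d(\mathfrak T)$. This is a closed normal subgroup of $\mathrm{GL}_d(\mathfrak T)$.

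**Definition 2.1.** A *Kisin matrix* is a matrix $B\in M_d(\mathfrak S)$ such that $B'=E^hB^{-1}$ exists and lies in $M_d(\mathfrak S)$. We put
$$\Pi_j=\varphi(B)\varphi^2(B)\cdots\varphi^j(B),\qquad Y_j(B)=\Pi_j\cdot\Pi_j(0)^{-1}\in M_d(\mathfrak T[1/p]).$$

**Lemma 2.2.** *(a) The $Y_j(B)$ are invertible and converge to a matrix $Y_\infty(B)\in\mathcal U_{c+1}Y_m(B)$.*

*(b) If $\nu>c$ and $\gamma\in1+u^\nu M_d(\mathfrak S)$, then $Y_j(B\gamma)\in\mathcal U_{\nu+1}Y_j(B)$ for all $j\le\infty$.*

*Proof.* Write $E=u^e+p\eta$ with $\eta\in W[[u]]^\times$. For $i\ge1$ the element $\varphi^i(\eta)E-\eta\varphi^i(E)$ is $u^e$ times a unit. So $u^e$ lies in $(E,\varphi^i(E))$ and in $(E,p)$. Hence $u^c$ is divisible in $\mathfrak T$ by $\varphi^i(E)^h$ and by $p^h$. Therefore $\varphi^i(B)^{-1}$ and $\varphi^i(B(0))^{-1}$ lie in $u^{-c}M_d(\mathfrak T)$.

It follows that
$$Y_j(B)Y_{j-1}(B)^{-1}=\Pi_{j-1}\,\varphi^j\big(BB(0)^{-1}\big)\,\Pi_{j-1}^{-1}$$
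lies in $\mathcal U_{p^j-jc}$ for $j>m$. This proves (a). For (b) we have
$$Y_j(B\gamma)Y_j(B)^{-1}=\prod_{i=1}^j\Pi_i\,\varphi^i(\gamma)\,\Pi_i^{-1}.$$
The $i$-th factor lies in $\mathcal U_{p^i\nu-ic}$, and $p^i\nu-ic>\nu$. ∎

**Proposition 2.3.** *Let $\{j,j'\}=\{m,\infty\}$. For every Kisin matrix $B$ there is $\gamma\in1+u^{c+1}M_d(\mathfrak S)$ with $\gamma\,Y_j(B\gamma)=Y_{j'}(B)$.*

*Proof.* We construct $\gamma_\nu$ for $\nu>c$ such that
$$\epsilon_\nu:=Y_{j'}(B)\big(\gamma_\nu Y_j(B\gamma_\nu)\big)^{-1}\in\mathcal U_\nu.$$
By Lemma 2.2(a) we can take $\gamma_{c+1}=1$. Given $\gamma_\nu$, lift $\epsilon_\nu$ to $\tilde\epsilon_\nu\in1+u^\nu M_d(\mathfrak S)$ and put $\gamma_{\nu+1}=\tilde\epsilon_\nu\gamma_\nu$. Then
$$\epsilon_{\nu+1}=\gamma_{\nu+1}\,Y_j(B\gamma_\nu)\,Y_j(B\gamma_{\nu+1})^{-1}\,\gamma_{\nu+1}^{-1},$$
which lies in $\mathcal U_{\nu+1}$ by Lemma 2.2(b). The $\gamma_\nu$ converge $u$-adically. By Lemma 2.2(b) again, their limit solves the equation. ∎

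An approximation in the same spirit, for the monodromy condition, appears in [LLHLM]. Modulo $p$ the correction $\gamma$ is harmless, by the following standard fact (compare [PR, §2]).

**Lemma 2.4.** *Let $R$ be an $\mathbb F_p$-algebra, and let $B_1,B_2\in M_d(R_W[[u]])$ be congruent modulo $u^{c+1}$, with $u^{eh}B_1^{-1}$ integral. Then $B_1=U^{-1}B_2\varphi(U)$ for some $U\in\mathrm{GL}_d(R_W[[u]])$.*

*Proof.* The map $U\mapsto B_2\varphi(U)B_1^{-1}$ preserves $1+u^{eh+1}M_d(R_W[[u]])$. It is a contraction there, since $p\nu-eh>\nu$ for $\nu>eh$. Take its fixed point. ∎

Now let $D=(\Phi,N,G)\in X(A)$. Let $\mathbb B^+=(A\otimes_{\mathbb Q_p}K)[[u-\pi]]$ be the $E$-adic completion of $A_W[u]$, and put
$$Q=\operatorname{diag}(E^{\mu_1},\dots,E^{\mu_d})\,G^{-1}\exp\big(-N\log(u/\pi)\big),\qquad Q'=E^hQ^{-1}.$$
Both lie in $M_d(\mathbb B^+)$. Modulo $E^h$ they are polynomial in $N$ and $G^{\pm1}$.

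We recall the following from [HH, §4, in particular Remark 4.3 and the proof of Theorem 4.6]. Let $\mathcal M$ be a $\varphi$-module on the open unit disc over $A$ whose Frobenius is an isomorphism away from $E=0$. It has a unique $\varphi$-equivariant meromorphic trivialization $\xi$ that is the identity at $u=0$. It is determined by its fiber at $0$ together with the lattice $\xi^{-1}(\mathcal M\otimes\mathbb B^+)$. For the module $\mathcal M(D)$ attached to $D$, these data are $\Phi$ and $Q^{-1}(\mathbb B^+)^d$.

We call a Kisin matrix a *model* of $D$ if the $\varphi$-module it defines on the disc is isomorphic to $\mathcal M(D)$. For $j\in\{m,\infty\}$, $g\in\mathrm{GL}_d(A_W)$ and $\kappa\in\mathrm{GL}_d(\mathfrak T[1/p])$, put $H=g^{-1}B(0)Y_j(B)^{-1}$ and consider the equations
$$B(0)=g\Phi\varphi(g)^{-1},\qquad B\equiv\kappa QH,\qquad B'\equiv H^{-1}Q'\kappa^{-1}\pmod{E^h}.\tag{$*_j$}$$
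Passing from $B$ to the matrix $B\gamma$ of Proposition 2.3 replaces $H$ by $H\gamma$. So it turns each equation of $(*_{j'})$ into the corresponding one of $(*_j)$.

**Lemma 2.5.** *A model of $D$ satisfies $(*_\infty)$ for some $g,\kappa$. Conversely, a Kisin matrix satisfying the first two equations of $(*_\infty)$ is a model of $D$.*

*Proof.* On the disc the matrices $B\,\Pi_j\Pi_j(0)^{-1}B(0)^{-1}$ converge, because consecutive ones differ by an element of $p^{-(j+1)h}u^{p^j}M_d(\mathfrak S)$. The limit $\xi$ satisfies $\xi B(0)=B\varphi(\xi)$ and $\xi(0)=1$, so it is the trivialization above.

Thus $B$ is a model if and only if there is $g$ with $B(0)=g\Phi\varphi(g)^{-1}$ and $(\xi g)^{-1}(\mathbb B^+)^d=Q^{-1}(\mathbb B^+)^d$. The last condition says $\xi g\in\mathrm{GL}_d(\mathbb B^+)Q$, which implies $(*_\infty)$.

Conversely, both lattices lie between $(\mathbb B^+)^d$ and $E^{-h}(\mathbb B^+)^d$. So they are determined by the kernels of $\xi g$ and $Q$ modulo $E^h$. The second equation makes these kernels equal. ∎

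## 3. The variety of reductions

Let $E_i\in W[u]$ be the characteristic polynomial of $\pi^{p^i}$ for $K/K_0$, with $\varphi^{-i}$ applied to its coefficients. Then $E$ divides $\varphi^i(E_i)$. Put
$$P_1=u(E_1\cdots E_m)^h,\qquad P=E^hP_1,\qquad n=\deg P=(m+1)eh+1>c.$$
We have $P\equiv u^n \bmod p$, and $E$ and $P_1$ are coprime over $K_0$. The formula for $Y_m(B)$ makes sense for any $B\in M_d(A_W[u])$ that is invertible modulo $P_1$, and it depends only on $B$ modulo $P_1$.

Let $\mathbb A^M$, with $M=2fd^2n$, be the affine space over $\mathbb Z_p$ whose $R$-points are the pairs $(B,B')$ of $d\times d$ matrices over $R_W[u]/(P)$. Let $\mathcal Y\subset\mathbb A^M$ be defined by $BB'=E^h$. We represent classes modulo $P$ by polynomials of degree $<n$.

**Construction 3.1.** A *parameter* for $D$ is a triple $(g,C,\kappa)$. Here $g$ and $\kappa$ are invertible matrices as in $(*_m)$, and $C$ is a polynomial matrix of degree $<meh$ such that $B_1=g\Phi\varphi(g)^{-1}+uC$ is invertible modulo $P_1$. The parameters form a non-empty open subset of $\mathbb A^{M/2}$.

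Put $H=g^{-1}B_1(0)Y_m(B_1)^{-1}$. By the Chinese remainder theorem there is a unique point $z(D;g,C,\kappa)=(B,B')$ of $\mathcal Y$ with
$$(B,B')\equiv(B_1,\,E^hB_1^{-1})\bmod P_1,\qquad (B,B')\equiv(\kappa QH,\,H^{-1}Q'\kappa^{-1})\bmod E^h.$$

By Cramer's rule the coordinates of $z$ are $z_1/z_0,\dots,z_M/z_0$. The $z_i$ are polynomials in the parameters with coefficients in $\mathcal O(X)$, and $z_0$ vanishes at no parameter. Let $\delta_0$ bound their degrees and put $\delta=\delta_0^{M/2}$. Let $\mathcal V$ be the $\mathbb Z_p$-module of forms of degree $\delta$ in $M+1$ variables. We define $\mathcal A$ to be the matrix, with entries in $\mathcal O(X)$, of the linear map
$$\mathcal V\ni\Psi\longmapsto\Psi(z_0,\dots,z_M).$$

**Lemma 3.2.** *Let $D\in X(A)$.*

*(a) Every model of $D$ is congruent modulo $(p,u^{c+1})$ to the first component of some $z(D;g,C,\kappa)\in\mathcal Y(A^\circ)$.*

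*(b) If $z(D;g,C,\kappa)=(B,B')$ lies in $\mathcal Y(A^\circ)$, then $D$ has a model congruent to $B$ modulo $u^{c+1}$.*

*Proof.* (a) By Lemma 2.5 and Proposition 2.3, a model is congruent modulo $u^{c+1}$ to a Kisin matrix $B$ satisfying $(*_m)$. Since $E$ is a unit in $A_W[u]/(P_1)$, the matrix $B$ is invertible there. So the class of $(B,B')$ modulo $P$ is a value of $z$.

(b) We have $BB'\in E^h(1+P_1M_d(\mathfrak S))$, so $B$ is a Kisin matrix. It satisfies the first two equations of $(*_m)$. Apply Proposition 2.3 and Lemma 2.5. ∎

For $D\in X(L)$ let $Z(D)\subset\mathcal Y(L)$ be the set of values of $z$. Let $\overline Z(D)\subset\mathcal Y(\tilde L)$ be the set of reductions of its integral points.

Let $\bar I(D)\subset\mathcal V\otimes\tilde L$ be the reduction of $\ker\mathcal A(D)\cap(\mathcal V\otimes\mathcal O_L)$. This is a point of the Grassmannian ${\rm Gr}$ of subspaces of $\mathcal V$ of all dimensions. To find its Plücker coordinates, up to sign, take the maximal minors of a maximal independent set of rows of $\mathcal A(D)$, divide by a largest one, and reduce. Hence the condition that $\bar I(D)$ lie in a given constructible subset of ${\rm Gr}_{\overline{\mathbb F}_p}$ is semi-algebraic.

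**Lemma 3.3.** *$\overline Z(D)$ is the zero set of $\bar I(D)$ in $\mathbb A^M(\tilde L)$.*

*Proof.* Let $\mathcal Z\subset\mathbb P^M_L$ be the Zariski closure of $Z(D)$. It is irreducible of some dimension $\rho\le M/2$, and has degree at most $\delta$ by Bézout's theorem. The constructible set $Z(D)$ is dense in $\mathcal Z(L)$ for the valuation topology. So it suffices to show that $\bar I(D)$ cuts out the reduction $\tilde{\mathcal Z}$ of $\mathcal Z(L)$.

The set $\tilde{\mathcal Z}$ is the special fiber of the flat closure of $\mathcal Z$. It is closed of dimension $\rho$, and $\bar I(D)$ vanishes on it.

Let $y\notin\tilde{\mathcal Z}$. Choose a linear projection to $\mathbb P^{\rho+1}_{\tilde L}$ whose center misses the cone over $\tilde{\mathcal Z}$ with vertex $y$. The image of $y$ is then outside the image of $\tilde{\mathcal Z}$. Lift the projection to $\mathcal O_L$. It maps $\mathcal Z$ onto a hypersurface of degree at most $\delta$, given by a form $\Psi$ of Gauss norm $1$.

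Every zero of the reduction of $\Psi$ lifts to a zero of $\Psi$, and so lies in the image of $\tilde{\mathcal Z}$. Pull $\Psi$ back and multiply it by a power of a coordinate that is non-zero at $y$. This gives an element of $\bar I(D)$ that does not vanish at $y$. ∎

Let $\Omega\supset\overline{\mathbb F}_p$ be algebraically closed. A point $y=(B,B')\in\mathcal Y(\Omega)$ defines a $\varphi$-module $M_y$ over $\Omega_W((u))$ with matrix $B$.

Since $K_\infty/K$ is totally wildly ramified, restriction to $\mathscr G_{K_\infty}$ is a bijection on irreducible mod $p$ representations. Let $\Sigma$ be the finite set of sequences $\underline\sigma=(\sigma_1,\dots,\sigma_s)$ of our chosen irreducibles with total dimension $d$. Fix a matrix $\Delta_i$, with coefficients in a finite field, for the étale $\varphi$-module of $\sigma_i|_{\mathscr G_{K_\infty}}$. For $a\in\Omega^\times$ let $\Delta_i(a)$ be its product with $(a,1,\dots,1)\in\Omega_W=\Omega^f$. For $a\in\overline{\mathbb F}_p^\times$ this corresponds to $\sigma_i\otimes{\rm ur}_a$.

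We say that $y$ has *shape* $(\underline\sigma,\underline a)$ if $M_y$ has a filtration whose graded pieces have the matrices $\Delta_i(a_i)$.

**Lemma 3.4.** *There is an integer $\nu$, independent of $\Omega$, such that $y$ has shape $(\underline\sigma,\underline a)$ if and only if the congruences*
$$UU'\equiv1,\qquad U\Delta\varphi(U')\equiv B\pmod{u^n}\tag{3.1}$$
*have a solution in $u^{-\nu}M_d(\Omega_W[[u]])$ with $\Delta$ block upper triangular with diagonal blocks $\Delta_i(a_i)$. Over any coefficient ring of characteristic $p$, a solution makes $B$ and $\Delta$ $\varphi$-conjugate.*

*Proof.* Given a solution, $U$ is invertible and $U\Delta\varphi(U)^{-1}\equiv B\bmod u^n$. So Lemma 2.4 applies.

Conversely, let $h'\ge eh$ bound the pole orders of all $\Delta_i^{\pm1}$. Given the filtration, an integral change of basis makes $B$ block upper triangular. The diagonal blocks $B_i$ are integral, and so are the $u^{eh}B_i^{-1}$. Choose invertible $U_i$ with $B_i\varphi(U_i)=U_i\Delta_i(a_i)$.

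The $u$-adic valuation $v$ of $U_i$ satisfies $pv\ge v-2h'$, so $v\ge-2h'$. The same holds for $U_i^{-1}$. Hence $\nu=2h'(p+1)$ works. ∎

Only finitely many coefficients of $U,U',\Delta$ occur in (3.1). By Chevalley's theorem there is thus a constructible set $\mathcal C_{\underline\sigma}\subset{\rm Gr}\times\mathbb G_m^s$, defined over a finite field, with the following description over every $\Omega$. It consists of the pairs $(J,\underline a)$ such that the zero set of $J$ contains a point of $\mathcal Y$ of shape $(\underline\sigma,\underline a)$.

For a semisimple $\bar\rho:\mathscr G_K\to\mathrm{GL}_d(\overline{\mathbb F}_p)$, only finitely many $(\underline\sigma,\underline a)$ satisfy $\bigoplus\sigma_i\otimes{\rm ur}_{a_i}\cong\bar\rho$. Let $X_{\bar\rho}$ be the set of $D$ with $(\bar I(D),\underline a)\in\mathcal C_{\underline\sigma}$ for one of them. It is semi-algebraic.

**Proposition 3.5.** *A point $D\in X(\overline{\mathbb Q}_p)$ lies in $X_{\bar\rho}$ if and only if it is weakly admissible and $V(D)$ has semisimplified reduction $\bar\rho$.*

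*Proof.* By Kisin's theory [Ki, 1.3.8, 1.3.13, 2.1.5], see also [HH, Proposition 6.7], $D$ has a model over a finite extension of $F$ if and only if it is weakly admissible. Moreover, every model defines the étale $\varphi$-module of a $\mathscr G_{K_\infty}$-stable lattice in $V(D)$.

By Lemmas 3.2 and 2.4, the set $\overline Z(D)$ is therefore non-empty exactly when $D$ is weakly admissible. For each of its points $y$, the module $M_y$ corresponds to the reduction of such a lattice. Now apply Lemma 3.3 and the Brauer–Nesbitt theorem. ∎

By (T), the sets $X_{\bar\rho}(L)$ are pairwise disjoint for every $L$.

## 4. Equations for the admissible locus

**Proposition 4.1.** *A point $D\in X(L)$ lies in $X_{\bar\rho}$ if and only if it is admissible and $V(D)$ has semisimplified reduction $\bar\rho$.*

*Proof.* 1. Let $D$ be admissible. The reduction of a lattice in $V(D)$ has finite image, so its semisimplification $\bar\rho$ is defined over $\overline{\mathbb F}_p$. Choose an affinoid neighborhood $\operatorname{Spa}(A,A^\circ)\subset X^{\rm adm}$ of $D$ that is defined by inequalities between polynomials.

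The coefficients of the characteristic polynomial of the universal family are continuous maps $\mathscr G_K\to A^\circ$. Modulo the open ideal $A^{\circ\circ}$ they take finitely many values, which we may represent by rational functions. So the points of this neighborhood with reduction $\bar\rho$ form a semi-algebraic set. It lies in $X_{\bar\rho}$ by Proposition 3.5 and (T), and it contains $D$.

2. Let $D\in X_{\bar\rho}(L)$. By Step 1 and disjointness, it suffices to show that $D$ is admissible. By Lemmas 3.3 and 3.4 there is a parameter such that $z(D;g,C,\kappa)$ is integral and its reduction admits a solution of (3.1). Here the $\Delta_i(a_i)$ are defined over a finite field, which we may assume to be the residue field $\mathbb F$ of $F$.

Lift the finitely many relevant unknown coefficients of this solution to $\mathcal O_L$. Together with $(D,g,C,\kappa)$ they give an $L$-point of an open subset of $X\times\mathbb A^{M/2}\times\mathbb A^{M'}$, for some $M'$. Choose a reduced affinoid neighborhood $\operatorname{Spa}(A,A^\circ)$ of this point such that

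- the coordinates of $z$ and of $\mathbb A^{M'}$ lie in $A^\circ$, and
- the finitely many equations (3.1) hold modulo $\mathfrak a=A^{\circ\circ}$.

By Lemma 3.2(b), the tautological filtered module over $A$ has a model $B$. By Lemmas 2.4 and 3.4, $B$ is $\varphi$-conjugate modulo $\mathfrak a$ to a block triangular matrix with diagonal blocks $\Delta_i(a_i)$.

3. By [HH, Theorem 7.11 and Corollary 7.12], the map $\operatorname{Spa}(A,A^\circ)\to X^{\rm ad}$ factors through $X^{\rm adm}$ once $B\varphi(U)=U$ has an invertible solution over $A^\circ\widehat\otimes W(\mathbb C_p^\flat)$. This is their ring $\widetilde{\mathscr A}$, because $\mathbb F_{p^f}((u))^{\rm sep}$ is dense in $\mathbb C_p^\flat$. We solve the equation by dévissage, as in [KL].

The ring is $\mathfrak a$-adically complete, with graded pieces $(\mathfrak a^i/\mathfrak a^{i+1})\widehat\otimes_{\mathbb F_p}\mathbb C_p^\flat$. On each piece $\varphi-1$ is surjective. Indeed, after choosing an $\mathbb F_p$-basis of $\mathfrak a^i/\mathfrak a^{i+1}$, one has to solve $x_l^p-x_l=y_l$ with $y_l\to0$, and one can take $x_l\to0$.

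Modulo $\mathfrak a$ the diagonal blocks become trivial over $\mathbb F\otimes\mathbb C_p^\flat$, since they come from Galois representations. The surjectivity of $\varphi-1$ then removes the other blocks, one superdiagonal at a time.

Finally, suppose $U^{-1}B\varphi(U)=1+Y$ with $Y\equiv0\bmod\mathfrak a^i$. Choose $Y'\equiv0\bmod\mathfrak a^i$ with $Y'-\varphi(Y')\equiv Y\bmod\mathfrak a^{i+1}$, and replace $U$ by $U(1+Y')$. This process converges to a solution. ∎

**Lemma 4.2.** *A point $x\in X^{\rm ad}$ lies in $X^{\rm adm}$ if and only if $D_x$ is admissible.*

*Proof.* Open sets are stable under generization, which gives one implication. For the other, write $x$ as a $\operatorname{Spa}(L,L^+)$-valued point.

Choose a stable lattice in $V(D_x)$, and a basis in which the reduction is block upper triangular with diagonal blocks over a finite field. By compactness, the entries below the diagonal blocks are bounded by a constant less than $1$. Rescale the $i$-th block of the basis by $\varpi^i$, with $|\varpi|<1$ close to $1$. The reduction becomes a block diagonal representation $\bar\rho$ over a finite field.

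By [HH, Proposition 8.17], the admissible modules framed in this way form the generic fiber of Kisin's semi-stable lifting ring of $\bar\rho$. This is a closed subspace of an open polydisc. The coordinates of our point are topologically nilpotent, so it extends to $\operatorname{Spa}(L,L^+)$.

Choosing bases, we obtain a $\operatorname{Spa}(L,L^+)$-valued point of $X^{\rm adm}$ whose filtered module is isomorphic to $D_x$. The isomorphism is an $L$-point of the algebraic group of changes of basis, hence a $\operatorname{Spa}(L,L^+)$-valued point of its adification. This group preserves $X^{\rm adm}$, so $x\in X^{\rm adm}$. ∎

**Theorem 4.3.** *There are a finite semi-algebraic partition of the weakly admissible locus and data $\tau,q,\Lambda_1,\dots,\Lambda_s$ on each piece with the properties (a), (b), (c) stated in the introduction.*

*Proof.* Type and Frobenius coordinates identify the semisimple representations of dimension $d$ with the $\overline{\mathbb F}_p$-points of a finite disjoint union $\mathcal S=\coprod_\tau\mathcal S_\tau$. Each $\mathcal S_\tau$ is open in some $\mathbb A^s$ with $s\le d$. Each $\underline\sigma\in\Sigma$ gives a finite morphism $\mathbb G_m^s\to\mathcal S$.

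Let $\mathcal C\subset{\rm Gr}\times\mathcal S$ be the union of the images of the $\mathcal C_{\underline\sigma}$. By finiteness, $D\in X_{\bar\rho}(L)$ if and only if $(\bar I(D),\bar\rho)\in\mathcal C$.

Let $\mathcal G\subset{\rm Gr}$ be the constructible set over which $\mathcal C$ has exactly one geometric point. By Proposition 3.5 and (T), a point $D\in X(L)$ is weakly admissible if and only if $\bar I(D)\in\mathcal G$, and every $X_{\bar\rho}$ lies in this locus.

Over $\mathcal G$, the set $\mathcal C$ is the graph of a map $\mathcal G\to\mathcal S$. A dominant morphism of irreducible varieties that is injective on geometric points is generically purely inseparable. So by noetherian induction we can split $\mathcal G$ into finitely many locally closed pieces with the following property. On each piece the type is constant and, for some power $q$ of $p$, the $q$-th powers of the coordinates of the map are quotients of forms in the Plücker coordinates, with nowhere vanishing denominators.

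Let the sets $S$ be the preimages of these pieces under $\bar I$, subdivided according to the first maximal independent set of rows of $\mathcal A(D)$. Lift the forms to $\overline{\mathbb Z}_p$ and evaluate them on the corresponding minors. Let the $\Lambda_i$ be the resulting quotients. This gives (c).

For $D\in S(L)$, the residues of the $\Lambda_i(D)$ are the $q$-th powers of the coordinates of the point of $\mathcal S(\tilde L)$ over $\bar I(D)$. They are algebraic over $\mathbb F_p$ exactly when this point is some $\bar\rho\in\mathcal S(\overline{\mathbb F}_p)$, that is, when $D\in X_{\bar\rho}$. Now (a) and (b) follow from Proposition 4.1 and Lemma 4.2. ∎

**Remark 4.4.** By [HH, Theorem 8.15], a family of filtered $(\varphi,N)$-modules over an adic space locally of finite type thus comes from a semi-stable family exactly when condition (a) holds at every point.

## 5. Variation of the filtration

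Let $X^{\rm cr}\subset X$ be the irreducible subvariety where $N=0$.

**Definition 5.1.** Let $U\subset X^{\rm cr}_{\overline{\mathbb Q}_p}$ be dense and open. A morphism $\Theta$ from $U$ to a projective space *detects admissibility* if, for every $L$, a weakly admissible $D\in U(L)$ is admissible exactly when the reduction of $\Theta(D)$ is defined over $\overline{\mathbb F}_p$.

**Theorem 5.2.** *If the flag variety of type $\mu$ has dimension at least $d$, then no $\Theta$ detects admissibility.*

*Proof.* Suppose that $\Theta$ does. Put
$$l_i=\tfrac1{ef}\sum_\psi(\mu_{\psi,d}+\dots+\mu_{\psi,d+1-i}),$$
where each $\mu_\psi$ is decreasing. Consider $\Phi$ over $\overline{\mathbb Q}_p$ such that $\Phi^f$ has distinct eigenvalues $\lambda_1,\dots,\lambda_d$. Its stable submodules are the sums of eigenlines. Hence there is a dense open set $U_\Phi$ of matrices $G$ on which every stable submodule of rank $i$ has Hodge number $l_i$. We only use $\Phi$ whose fiber meets $U$, and shrink $U_\Phi$ to lie in $U$.

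1. Suppose $v_p(\lambda_i)=f(l_i-l_{i-1})$ for all $i$. Then every $D\in U_\Phi$ is a successive extension of weakly admissible rank one modules that do not depend on $G$. So the semisimplified reduction is constant on $U_\Phi(\overline{\mathbb Q}_p)$. By (T) and Proposition 4.1, all of $U_\Phi(L)$ is admissible.

A non-constant rational function on $U_\Phi$ omits only finitely many values in $L$. For $\tilde L\ne\overline{\mathbb F}_p$ it therefore takes a value with transcendental residue. So $\Theta$ is constant on $U_\Phi$.

These $\Phi$ form a non-empty $p$-adically open set, which is Zariski dense. Hence $\Theta$ does not depend on $G$ anywhere on $U$.

2. Now choose $\Phi$ with $v_p(\lambda_i)=fl_d/d$ for all $i$. As $\mu$ is not central, $l_i<il_d/d$ for $0<i<d$. So every $D\in U_\Phi$ is weakly admissible, and $V(D)$ is irreducible at the $\overline{\mathbb Q}_p$-points. By Step 1, $\Theta$ is constant on $U_\Phi$. Thus $U_\Phi^{\rm ad}\subset X^{\rm adm}$ by Lemma 4.2.

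The traces of the universal family are then bounded analytic functions on the irreducible variety $U_\Phi$. Such functions are constant: join two points by an irreducible curve, normalize it, and extend the function over the punctures. So all the $V(D)$ for $D\in U_\Phi(\overline{\mathbb Q}_p)$ are isomorphic, and so are all these $D$.

Consequently ${\rm Aut}(\Phi)\cong\mathbb G_m^d$ has a dense orbit on the flag variety. The scalars act trivially, so the flag variety has dimension at most $d-1$. This is a contradiction. ∎

## 6. Two-dimensional crystalline representations of $\mathscr G_{\mathbb Q_p}$

Let $K=\mathbb Q_p$ and $\mu=(k-1,0)$, and put $r=k-2\ge0$. Let $D_{k,a}$ be the filtered $\varphi$-module whose Frobenius has trace $a$ and determinant $p^{k-1}$ and whose filtration is not an eigenline. Let $\overline V_{k,a}$ be the semisimplified reduction of $V_{k,a}=V(D_{k,a})^*$. Its determinant is $\omega^{r+1}$, where $\omega$ is the mod $p$ cyclotomic character.

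For $\epsilon\in\{1,\dots,p-1\}$ define integers $c_{ll'}$, for $0\le l,l'\le r$, by
$$\sum_l c_{ll'}z^l=\big(1+(p\epsilon-1)z\big)^{r-l'}(1-z)^{l'}.$$
For $\epsilon=1$ these are the $p$-ary Krawtchouk numbers. Given distinct classes $i_1,i_2$ modulo $p+1$, let $T_{\alpha\beta}$ be the matrix of the $(p+1)c_{ll'}$ with $l\equiv i_\alpha$ and $l'\equiv i_\beta$. Put
$$\theta(a,t)=\det\begin{pmatrix}tT_{11}-a&T_{12}\\(\epsilon^{-r}-t^2)T_{21}&-tT_{22}-a\end{pmatrix}$$
and $\Lambda^\epsilon_{i_1,i_2}(a)=-\partial_t\theta(a,0)/\theta(a,0)$. Explicitly,
$$\Lambda^\epsilon_{i_1,i_2}(a)=a\operatorname{tr}\big(T_{11}(a^2-\epsilon^{-r}T_{12}T_{21})^{-1}\big)-a\operatorname{tr}\big(T_{22}(a^2-\epsilon^{-r}T_{21}T_{12})^{-1}\big).$$

The *standard pair* is $(i_1,i_2)=(\lfloor r/2\rfloor,\lfloor(r+p+1)/2\rfloor)$. For it we write $\Lambda^\epsilon$, and we put $\Lambda=\Lambda^1$. If $2b+s\equiv r\bmod(p+1)$, then the standard pair consists of the classes $b+\lfloor s/2\rfloor$ and $b+\lfloor(s+p+1)/2\rfloor$. Therefore:

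(6.1) If moreover $0\le s\le p-1$, then exactly one member of the standard pair lies in $\{b,\dots,b+s\}$.

For $j\in\mathbb Z/(p-1)$ let $s_j\in\{0,\dots,p-2\}$ be congruent to $r-2j$, and put
$$b_j=\frac{s_j+(p+1)j-r}{p-1}\in\mathbb Z/(p+1).$$
Then $2b_j+s_j\equiv r$. Define $g_j:\mathbb Z/(p+1)\to\mathbb F_p$ by $g_j(b_j+l)=(-1)^{b_j+l}\binom{s_j}{l}$ for $0\le l\le p$. Its support is $I_j=\{b_j,\dots,b_j+s_j\}$. For the standard pair, $\gamma_j:=g_j(i_1)-g_j(i_2)$ is non-zero by (6.1).

**Theorem 6.1.** *Let $p$ be any prime and $a\in\overline{\mathbb Q}_p$ with $|a|<1$.*

*(a) If $\overline V_{k,a}={\rm ind}(\omega_2^{s_j+1})\otimes\omega^j$, then $\Lambda^\epsilon_{i_1,i_2}(a)$ reduces to $\infty$ if and only if exactly one of $i_1,i_2$ lies in $I_j$. In particular $\Lambda(a)$ reduces to $\infty$.*

*(b) If $\overline V_{k,a}={\rm ur}_{\lambda_1}\omega^{j_1}\oplus{\rm ur}_{\lambda_2}\omega^{j_2}$, then $\Lambda^\epsilon(a)$ is integral, with residue*
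$$\gamma_{j_1}\lambda_1\epsilon^{j_1}+\gamma_{j_2}\lambda_2\epsilon^{j_2}.$$

These two cases exhaust the semisimple representations with determinant $\omega^{r+1}$.

For the proof we recall the input from the $p$-adic Langlands correspondence. Let $F$ be large, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. Let ${\rm Ind}$ denote compact induction from $\mathbb Q_p^\times\mathrm{GL}_2(\mathbb Z_p)$ to $\mathrm{GL}_2(\mathbb Q_p)$, with $p$ acting trivially. The Hecke operator on ${\rm Ind}\,{\rm Sym}^r$ is
$$T[1,v]=\sum_g[g,{\rm Sym}^r(pg^{-1})v],$$
where $g$ runs through the integral matrices with determinant of valuation one, modulo $\mathrm{GL}_2(\mathbb Z_p)$.

Let $\Pi^\circ$ be the image of ${\rm Ind}\,{\rm Sym}^r\mathcal O^2$ in $({\rm Ind}\,{\rm Sym}^rF^2)/(T-a)$, and put
$$\pi_{j,\lambda}=\big(({\rm Ind}\,{\rm Sym}^{s_j}\mathbb F^2)/(T-\lambda)\big)\otimes(\omega^j\circ\det).$$
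Here $T-\lambda$ is injective [BL]. The following results of Barthel–Livné, Breuil, Berger–Breuil and Berger [Be] are collected in [BG, §2].

- The representation $\pi_{j,\lambda}$ is irreducible unless $s_j=0$ and $\lambda=\pm1$. In that case it has length two, with a one-dimensional quotient.
- Suppose $a^2\ne4p^{r+1}$ and $a^2\ne(p+1)^2p^r$. Then $\Pi^\circ/\varpi$ has finite length. It has the same Jordan–Hölder factors as $\pi_{j,0}$ in case (a), and as $\pi_{j_1,1/\lambda_1}\oplus\pi_{j_2,1/\lambda_2}$ in case (b).

We test these representations against the homology of a cocompact lattice with coefficients in a one-parameter local system. Related constructions are the abstract automorphic forms of [LTXZ] and the $p$-arithmetic homology of [Ta].

**Construction 6.2.** Identify $\mathbb Z_p^2$ with $\mathbb Z_{p^2}$, whose conjugation we write $v\mapsto v^*$. Choose units $x,y$ with $x^*=-x$ and $yy^*=x^2(p\epsilon-1)$. Let $w$ be the map $v\mapsto xv+yv^*$. In a suitable basis $e_1,e_2$ of $\mathcal O^2$, multiplication by a $(p^2-1)$-th root of unity $\zeta$ and the map $w$ have the matrices
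$$\begin{pmatrix}\zeta&0\\0&\zeta^p\end{pmatrix},\qquad x\begin{pmatrix}1&1\\p\epsilon-1&-1\end{pmatrix}.$$
We have $w^2=-\det w=p\nu$ with $\nu=\epsilon x^2\in\mathbb Z_p^\times$, and $x^{p-1}\equiv-1\bmod p$.

Let $\Gamma_0$ be generated by $\mathbb Q_p^\times$ and the $\zeta$, and let $\Gamma_1$ be generated by $\mathbb Q_p^\times$ and $w$. On the Bruhat–Tits tree, $\Gamma_0/\mathbb Q_p^\times$ permutes the $p+1$ neighbors of the standard vertex simply transitively, and $w$ flips an edge at that vertex. So the group $\Gamma$ that they generate is their amalgam over $\mathbb Q_p^\times$. It acts transitively on the vertices, with stabilizer $\Gamma_0$. Hence ${\rm Ind}$ restricts to induction from $\Gamma_0$ to $\Gamma$.

We make $\mathcal L=\mathcal O[t]f_1\oplus\mathcal O[t]f_2$ a right $\Gamma$-module. The center acts as on ${\rm Sym}^r$, and
$$f_\alpha\zeta=\zeta^{r+(p-1)i_\alpha}f_\alpha,\qquad f_\beta w=(\epsilon x)^r\sum_\alpha J_{\alpha\beta}f_\alpha,\qquad J=\begin{pmatrix}t&1\\\epsilon^{-r}-t^2&-t\end{pmatrix}.$$
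This is consistent because $J^2=\epsilon^{-r}$.

For a representation $\Pi$ with the same central character put $H_i(\Pi)=H_i(\Gamma/\mathbb Q_p^\times,\mathcal L\otimes_{\mathcal O}\Pi)$. The two vertex groups have no higher homology here, since $p+1$ is a unit and $f_2,f_2w$ is a basis of $\mathcal L$. By Mayer–Vietoris, $H_i=0$ for $i\ge2$, and $H_1$ and $H_0$ are the kernel and cokernel of
$$\mathcal L\otimes_{\mathcal O}\Pi\longrightarrow(\mathcal L\otimes_{\Gamma_0}\Pi)\oplus(\mathcal L\otimes_{\Gamma_1}\Pi).\tag{6.2}$$
By Shapiro's lemma, $H_1({\rm Ind}\,\sigma)=0$ and $H_0({\rm Ind}\,\sigma)=\mathcal L\otimes_{\Gamma_0}\sigma$.

**Lemma 6.3.** *(a) The determinant of $T-a$ on $H_0({\rm Ind}\,{\rm Sym}^r\mathcal O^2)$ is $\theta(a,t)$.*

*(b) On $H_0(({\rm Ind}\,{\rm Sym}^{s_j}\mathbb F^2)\otimes(\omega^j\circ\det))$ the operator $T$ has the matrix $\big(\epsilon^jg_j(i_\alpha)J_{\alpha\beta}\big)$, indexed by those $\alpha,\beta$ with $i_\alpha,i_\beta\in I_j$.*

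*Proof.* Put $v_l=e_1^{r-l}e_2^l$. The module in (a) has the basis $f_\alpha\otimes v_l$ with $l\equiv i_\alpha$. Use the $p+1$ representatives $g=\zeta w$, for which $pg^{-1}=\nu^{-1}w\zeta^{-1}$. Then
$$T(f_\beta\otimes v_{l'})=(p+1)\nu^{-r}\,f_\beta w\otimes{\rm Sym}^r(w)v_{l'}=(p+1)\sum_{\alpha,\ l\equiv i_\alpha}J_{\alpha\beta}c_{ll'}\,f_\alpha\otimes v_l.$$
This proves (a).

In (b) write $s=s_j$ and $b=b_j$. Now $\zeta$ acts on the twisted vector $v_l$ by $\zeta^{s+(p-1)l+(p+1)j}=\zeta^{r+(p-1)(b+l)}$. So the basis consists of the $f_\alpha\otimes v_l$ with $b+l\equiv i_\alpha$.

Modulo $p$, the $(l,l')$ entry of ${\rm Sym}^s(w)$ is $x^s(-1)^l\binom sl$. The twist contributes $\omega^j(\det w)^{-1}=(-\nu)^{-j}$. The same computation as in (a) gives the entries $(-1)^l\binom sl J_{\alpha\beta}$, multiplied by
$$(\epsilon x)^r(-\nu)^{-j}\nu^{-s}x^s=(-1)^j\epsilon^{r-j-s}x^{(p-1)(j-b)}=(-1)^b\epsilon^j.\qquad∎$$

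*Proof of Theorem 6.1.* The reductions of $V_{k,a}$ and of $\Lambda^\epsilon_{i_1,i_2}(a)$ are locally constant in $a$, so we may exclude finitely many values of $a$. We treat an arbitrary pair in case (a), and the standard pair in case (b).

1. Call an $\mathbb F$-representation *good* if $H_1=0$ and $H_0$ is finite-dimensional. In that case let $\chi\in\mathbb F[t]$ be the characteristic polynomial of $t$ on $H_0$. Extensions of good representations are good, and $\chi$ is multiplicative.

By Lemma 6.3(b) the relevant $\pi_{j,\lambda}$ are good. Up to a constant, their $\chi$ is as follows.

- For $\lambda=0$, it is $t$ if exactly one $i_\alpha$ lies in $I_j$, and $1$ otherwise.
- For the standard pair, it is $\gamma_j\epsilon^jt-\lambda$.

Suppose $\pi_{j,\lambda}$ is reducible, so that we are using the standard pair. Let $\eta$ be its one-dimensional quotient. Then $H_0(\eta)$ is finite-dimensional, being a quotient of $H_0(\pi_{j,\lambda})$. By (6.1), the map (6.2) for $\eta$ is a map between free $\mathbb F[t]$-modules of rank two. So it is injective, and $\eta$ is good. By the long exact sequence, the other factor is good as well.

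Thus $\Pi^\circ/\varpi$ is good, and its $\chi$ is the product of those of the $\pi_{j,\lambda}$ that occur.

2. The $\mathcal O[t]$-module $H_0(\Pi^\circ)$ is finitely generated. By Step 1 it has no $\varpi$-torsion, and its reduction $H_0(\Pi^\circ/\varpi)$ is finite-dimensional. So $\widehat H=H_0(\Pi^\circ)\otimes_{\mathcal O[t]}\mathcal O\langle t\rangle$ is finite free over $\mathcal O$.

By Lemma 6.3(a), $\widehat H[1/p]$ is the cokernel of a matrix with determinant $\theta(a,t)$ over the principal ideal domain $F\langle t\rangle$. Hence $\theta(a,t)$ is a unit of $F\langle t\rangle$ times the characteristic polynomial of $t$ on $\widehat H$. Scaled to have Gauss norm one, $\theta(a,t)$ therefore reduces to a non-zero constant multiple of the polynomial $\chi$ of $\Pi^\circ/\varpi$.

So $\Lambda^\epsilon_{i_1,i_2}(a)$ reduces to $-\chi'(0)/\chi(0)$. Inserting the values from Step 1 gives (a) and (b). ∎

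**Remark 6.4.** These formulas determine $\overline V_{k,a}$. In case (a) they give $I_j$ up to complement. The set $I_j$ determines $j$, and for $s_j>0$ its complement is $I_{j+s_j}$, which belongs to an isomorphic representation.

In case (b), varying $\epsilon$ gives both characters, unless $j_1=j_2$ and $\lambda_1=-\lambda_2$. For odd $p$, two values of $j_1$ then remain, both with $s_{j_1}=p-2$. The proof above also applies to them with the pair $(\lfloor r/2\rfloor,\lfloor r/2\rfloor+1)$. For this pair $\chi$ has degree two for one value and degree zero for the other.

**Corollary 6.5.** *On the open subset of $X^{\rm cr}$ where the filtration is not an eigenline, put $\alpha=\operatorname{tr}\Phi$ and $\beta=p^{1-k}\det\Phi$. Then the map*
$$\Theta=\big(\alpha,\ \beta,\ \Lambda(\alpha/\sqrt\beta)^2\big)$$
*to $(\mathbb P^1)^3\subset\mathbb P^7$ detects admissibility.*

*Proof.* As $\Lambda$ is odd, $\Theta$ is a morphism. A weakly admissible point has $|\beta|=1$ and $|\alpha|\le1$. It is an unramified twist of $D_{k,a}$ with $a=\alpha/\sqrt\beta$.

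We claim that on weakly admissible $\overline{\mathbb Q}_p$-points the reductions of $\Theta(D)$ and of $V(D)$ determine each other up to finitely many possibilities. For $|a|<1$ this follows from Theorem 6.1.

For $|a|=1$ the representation is ordinary, and it suffices to see that the reduction of $\Lambda(a)$ depends only on that of $a$. Modulo $p$ we have $c_{ll'}=(-1)^l\binom rl$. So $T_{12}T_{21}$ and $T_{21}T_{12}$ have rank at most one modulo $p$. Their trace is the product of the coefficients of $z^{i_1}$ and $z^{i_2}$ in $(1-z)^r\in\mathbb F_p[z]/(z^{p+1}-1)$.

In this ring $(1-z)^p=-z^{-1}(1-z)$. Hence $(1-z)^r=\pm z^b(1-z)^s$ with $s\le p-1$ and $2b+s\equiv r$, and the trace vanishes by (6.1). Both matrices are therefore nilpotent modulo $p$, so the inverses in the formula for $\Lambda(a)$ are integral. This proves the claim.

On weakly admissible $\overline{\mathbb Q}_p$-points, each $X_{\bar\rho}$ is thus covered by finitely many fibers of the reduction of $\Theta$ over $\overline{\mathbb F}_p$-points. Likewise each such fiber is covered by finitely many $X_{\bar\rho}$. By (T) the same holds over every $L$. Now apply Proposition 4.1. ∎

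**Example 6.6.** For $p=2$ and $k=4$ one finds $\Lambda(a)=-3a/(a^2-18)$. So for $|a|<1$ the reduction is reducible exactly when $v_2(a)\ge1$.

For $p=5$ and $k=12$, writing $a=6b$, one finds
$$\Lambda(a)=\frac{895}{b}-\frac{2142\,b}{b^2-3512320}.$$
At Ramanujan's $a=\tau(5)=4830$ the residue is $2$. This equals $\gamma_1+\gamma_2=-1-2$ in $\mathbb F_5$, in agreement with the classical reduction $\omega\oplus\omega^2$.
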